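\documentclass[10pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\Set}{\mathbb{S}_{\textup{\'et}}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\MSp}{\mathrm{MSp}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\HZ}{\mathrm{H}\mathbb{Z}}
\newcommand{\HQ}{\mathrm{H}\mathbb{Q}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Rea}{\mathrm{Re}}
\newcommand{\cC}{\mathcal{C}}

\numberwithin{equation}{section}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
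\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title{On the nilpotence theorem for compact motivic spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be any field, and invert its exponential characteristic. We prove a nilpotence theorem for self-maps of arbitrary compact objects of $\SH(F)$, in every bidegree, with no cellularity or completeness hypothesis. Apart from a condition on real realizations, nilpotence is detected by algebraic cobordism in nonnegative Chow degree, and by comodules in pure motives in nonpositive Chow degree. The range for algebraic cobordism is sharp, and an elliptic curve shows that the corresponding statement for smash powers is false. As an application, we determine when a compact motivic spectrum of type at least $n$ has a $v_n$-self map, at all heights and over every field.
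\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
The chromatic picture of stable homotopy theory rests on two theorems. The nilpotence theorem of Devinatz--Hopkins--Smith says that a self-map of a finite spectrum is nilpotent if it is nilpotent in complex cobordism \cite{DHS88}. The periodicity theorem of Hopkins--Smith says that a finite spectrum of type $n$ has a $v_n$-self map, unique up to iteration \cite{HS98}. Together they give meaning to the $v_n$-periodic layers of the stable stems.

Much computational work in motivic homotopy theory is organized around the same picture. The $\mathrm{kq}$-resolution of Culver--Quigley \cite{CQ21} and Morris's computation of the cooperations of $\mathrm{kq}$ over $\R$ \cite{Mor25} both aim at the $v_1$-periodic layer of $\pi_{**}^F(\bS)$; see \cite{Mor26} for a survey. However, the naive analogues of both theorems are false. The Hopf map $\eta\in\pi_{1,1}^F(\bS)$ is zero in algebraic cobordism and is not nilpotent. Andrews, Gheorghe and Krause found many more such exotic maps \cite{And18,Ghe17,Kra18}. Over $\R$, Bhattacharya--Guillou--Li found complexes of type one with no $v_1$-self map \cite{BGL22}.

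The problem of finding the correct statements is discussed by Joachimi \cite{Joa15} and Hornbostel \cite{Hor15}. Positive results have mostly concerned cellular spectra over $\C$, as in the work of Krause \cite{Kra18} and Stahn \cite{Sta21}. After completion that category has a purely topological model. The category of all compact motivic spectra is far larger, since it contains every smooth variety, and its thick ideals are unknown even over $\C$. For this category the closest earlier result is Bachmann's conservativity theorem \cite{Bac18b}, which one may view as a nilpotence theorem for identity maps. Mattis--Tubach prove \'etale versions of the theorems of May and Nishida \cite{MT25}. For nilpotence and periodicity in equivariant homotopy theory, see \cite{BGH20,BC24,BHLM26}.

\subsection{Main results}
The goal of this paper is to prove a nilpotence theorem for all compact motivic spectra over all fields. The answer depends on the sign of the \emph{Chow degree} $s-2w$ of a bidegree $(s,w)$.

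For an ordering $\alpha$ of $F$, let $r_\alpha$ denote real realization. Let $\Rea_p$ denote $p$-adic \'etale realization over $\overline F$; for $F\subseteq\C$ this is completed Betti realization. Let $\bS_{c=0}$ denote the truncation of the sphere in the Chow $t$-structure of Bachmann--Kong--Wang--Xu \cite{BKWX22}. Fix a subring $\Lambda\subseteq\Q$ in which the exponential characteristic of $F$ is invertible.

\begin{letterthm}[Theorem \ref{thm:nil}]\label{A}
Let $X\in\SH(F)_\Lambda$ be compact, and let $f\colon\Sigma^{s,w}X\to X$ be a map such that $r_\alpha f$ is nilpotent for every ordering $\alpha$ of $F$.
\begin{enumerate}
\item If $s\ge 2w$, then $f$ is nilpotent if and only if $\MGL\otimes f$ is nilpotent.
\item If $s\le 2w$, then $f$ is nilpotent if and only if $\bS_{c=0}\otimes f$ is nilpotent.
\item If $s>2w$, then $f$ is nilpotent if and only if $\HQ\otimes f$ is nilpotent and $\Rea_p(f)/p$ is nilpotent for each prime $p\notin\Lambda^\times$.
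\end{enumerate}
\end{letterthm}

The hypothesis on real realizations is necessary for nilpotence, and it is empty unless $F$ is formally real. The condition in (2) is algebraic: by \cite{BKWX22}, modules over $\bS_{c=0}$ form a stable category of $\MU_*\MU$-comodules in presheaves on pure motives. By (3), nilpotence on a torsion object in positive Chow degree is a question in topology. In nonnegative Chow degree the single spectrum $\MSp$ detects nilpotence, with no side condition and over general bases (Corollary \ref{cor:msp}).

Theorem \ref{A} is sharp in two senses. Here we note that a self-map of a compact object with $s<w$ is always nilpotent, by Morel's connectivity theorem.

\begin{letterthm}[Propositions \ref{prop:sharp} and \ref{prop:smash}]\label{B}\leavevmode
\begin{enumerate}
\item If $\operatorname{char}F\ne2$ and $w\le s<2w$, then some compact object has a non-nilpotent self-map of bidegree $(s,w)$ which is nilpotent in $\MGL$ and in all real realizations.
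\item Over $\C$ there are an abelian surface $V$ and a map $\Sigma^\infty_+V\to\bS$ which is zero after tensoring with $\MGL$ or with $\bS_{c=0}$, but has no vanishing smash power.
\end{enumerate}
\end{letterthm}

Thus the self-map form and the smash product form of the nilpotence theorem, which classically have the same detecting spectrum, behave differently for algebraic varieties.

As an application, we obtain a periodicity theorem. Fix a prime $p\ne\operatorname{char}F$. A compact $p$-local $X$ has \emph{type $\ge n$} if $v_0,\dots,v_{n-1}$ act nilpotently on $\MGL\otimes X$. It has \emph{real type $\ge n$} if every $r_\alpha X$ has type $\ge n$. Let $\cC_n(F)$ be the thick ideal of objects with both properties. A \emph{$v_n$-self map} is a self-map which induces a positive power of $v_n$ on $\MGL\otimes X$.

\begin{letterthm}[Theorems \ref{thm:per}, \ref{thm:iff} and \ref{thm:moore}]\label{C}
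Let $n\ge1$.
\begin{enumerate}
\item Let $X\in\SH(F)_{(p)}$ be compact of type $\ge n$. If $p$ is odd, then $X$ has a $v_n$-self map. If $p=2$, then $X$ has one if and only if it has real type $\ge n$.
\item On $\cC_n(F)$ these maps may be chosen so that they commute, up to iteration, with every morphism.
\item The thick ideal $\cC_n(F)$ is generated by a generalized Moore spectrum defined over the prime field, and $\bigcap_n\cC_n(F)=0$.
\end{enumerate}
\end{letterthm}

In particular, every nonzero compact $p$-power torsion motivic spectrum has a non-nilpotent self-map of bidegree $(2k,k)$ for some $k>0$.

Our strategy has three steps.
\begin{itemize}
\item[(1)] First, we show that modulo $(p,\rho,\tau)$ the Adams--Novikov tower of any compact object has a vanishing line, measured by Chow degree plus filtration.
\item[(2)] Next, we show that each hypothesis of Theorem \ref{A} pushes the iterates of $f$ across this line. What remains is rational, real or \'etale, and is controlled by known theorems.
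\item[(3)] Last, we use the same line to lift classical self-maps from the \'etale category. A norm from $\Q(i)$ to $\Q$ accounts for the real places.
\end{itemize}
Step (1) is a statement of Lichtenbaum--Quillen type. Comparisons of this kind for the sphere are due to Gheorghe--Isaksen over $\C$ \cite{GI17} and to Bachmann--Burklund--Xu over more general fields \cite{BBX25}. Our main inputs are the convergence and descent theorems of Levine \cite{Lev13} and Bachmann--Elmanto--\O stv\ae r \cite{BEO}.

\subsection{Future directions}

\subsubsection*{Exotic self-maps}
Theorem \ref{A}(2) decides whether a given map of negative Chow degree is nilpotent. We do not determine which self-maps of $\bS_{c=0}\otimes X$ in that range have an iterate which lifts to $X$.

\subsubsection*{Smash nilpotence}
The map in Theorem \ref{B}(2) is detected by degenerating an elliptic curve. This suggests that a detection theorem for smash powers should involve specialization along valuations of $F$.

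\subsection{Organization}
Part \ref{part1} contains the preliminaries. In Section \ref{sec:back} we recall the results that we use. In Section \ref{sec:van} we prove the vanishing line and a descent lemma.

Part \ref{part2} contains the main results. We prove Theorem \ref{A} in Section \ref{sec:nil} and Theorem \ref{B} in Section \ref{sec:sharp}. In Section \ref{sec:lift} we construct self-maps on $\rho$-torsion objects, and in Section \ref{sec:per} we prove Theorem \ref{C}.

\subsection{Notation and Conventions}
\begin{itemize}
\item The exponential characteristic is always inverted. Passing to the perfect closure then does not change $\SH(F)$ \cite{EK20}, so we assume that $F$ is perfect.
\item A field is \emph{small} if it is the perfect closure of a finitely generated field. Then $\mathrm{vcd}_p(F)=\mathrm{cd}_pF(\sqrt{-1})$ is finite.
\item $\rho\in\pi_{-1,-1}^F(\bS)$ is the class of $-1$. We omit $F$ from $\pi_{**}^F$ when it is clear.
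\item $DX$ is the dual of $X$, and $\End(X)=DX\otimes X$. A \emph{ring} is an $\mathbb{E}_1$-ring, and a \emph{commutative ring} is an $\mathbb{E}_\infty$-ring.
\item A \emph{shift} is a functor $\Sigma^{s,w}$. Thick subcategories are closed under all shifts.
\item $I$ is the fiber of $\bS\to\MGL$, and $I^m=I^{\otimes m}$.
\item $v_n\in\MU_{2(p^n-1)}$ is the coefficient of $x^{p^n}$ in the $p$-series, so $v_0=p$. It acts through the map $\MU_{2*}\to\MGL_{2*,*}$.
\end{itemize}

\part{Preliminaries}\label{part1}

\section{Stable motivic homotopy theory}\label{sec:back}
In this section we collect known results in the form in which we need them.

\subsection{Compact objects}
The compact objects of $\SH(F)_\Lambda$ are the dualizable ones. They form the thick subcategory generated by smooth projective varieties \cite[Appendix B]{LYZ19}, \cite{EK20}. If $F$ is a filtered union of subfields, then compact objects descend to one of the subfields. So do maps from a compact object to an object which descends, and homotopies between such maps. We refer to this as \emph{continuity}.

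Let $f$ be a self-map of a compact $X$, with telescope $f^{-1}X$, and let $E$ be a ring. By compactness, the following are equivalent: $E\otimes f$ is nilpotent; $E\otimes f^{-1}X=0$; the image of $f$ in $E_{**}\End(X)$ is nilpotent.

We will often use the following observation. Let $R$ be a ring and let $P\to\bS$ be a map. If $x\in\pi_{**}R$ lifts to $P\otimes R$, then $x^m$ lifts to $P^{\otimes m}\otimes R$.

\subsection{Real realization}
Bachmann \cite{Bac18a} identifies $\SH(F)[\rho^{-1}]$ with sheaves of spectra on the profinite space of orderings of $F$, compatibly with field extensions. The stalks are the symmetric monoidal functors $r_\alpha\colon\SH(F)\to\Sp$. They preserve colimits, and $Z[\rho^{-1}]=0$ if and only if $r_\alpha Z=0$ for all $\alpha$. For $F=\R$ the functor $r_\alpha$ is induced by taking real points.

After inverting $2$, every object splits as $Z^+\oplus Z^-$. The element $\rho$ is nilpotent on $Z^+$ and invertible on $Z^-$ \cite[Lemma 39]{Bac18a}, and $\MGL\otimes Z^-=0$. Rationally, $\bS_\Q^+\simeq\HQ$ \cite[Chapter 16]{CD19}.

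\subsection{\'Etale realization}
Fix $p\ne\operatorname{char}F$. Let $\Set$ be the \'etale hyperlocalization of $\bS$, a commutative ring in $\SH(F)$.

\begin{thm}[{\cite[Theorems 1.1 and 1.2, Sections 3 and 4]{BEO}}]\label{thm:beo}
For suitable positive integers $i,j,r$, the spectrum $K=\bS/(p^i,\rho^j)$ has a self-map $\tau\colon\Sigma^{0,-r}K\to K$ over the prime field such that the following hold whenever $\mathrm{vcd}_p(F)<\infty$.
\begin{enumerate}
\item For every $E\in\SH(F)$, the map $E\otimes K\to E\otimes K[\tau^{-1}]$ is an \'etale localization.
\item The slice filtration on each group $\pi_{s,w}^F(K)$ is separated.
\end{enumerate}
\end{thm}

We fix such a $K$ and write $A=K/\tau$. A compact object $Y$ is \emph{$(p,\rho)$-torsion} if $p$ and $\rho$ act nilpotently on it. Such a $Y$ lies in the thick subcategory generated by $Y\otimes K$. Hence, if $\mathrm{vcd}_p(F)<\infty$, then $E\otimes Y\otimes\Set$ is the \'etale localization of $E\otimes Y$ for every $E$, and its formation commutes with algebraic field extensions.

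By rigidity \cite{Bac21}, the $p$-complete \'etale motivic category of $\overline F$ is $\Sp_p^\wedge$. This defines the symmetric monoidal functor $\Rea_p\colon\SH(F)\to\Sp_p^\wedge$. After trivializing the Tate twist, we have
\begin{equation}\label{eq:rig}
\pi_{s,w}^{\overline F}(E\otimes Y\otimes\Set)\cong\pi_s(\Rea_pE\otimes\Rea_pY)
\end{equation}
for $Y$ as above, and $\Rea_pY$ is a finite $p$-power torsion spectrum. Moreover $\Rea_p\MGL\simeq\MU_p^\wedge$ as oriented ring spectra; see \cite{Qui07,ELSO22}.

\subsection{Algebraic cobordism and the Chow $t$-structure}
By the Hopkins--Morel--Hoyois theorem \cite{Hoy15}, $\HZ$ is the quotient of $\MGL$ by polynomial generators of $\MU_*$. The $q$-th slice of $\MGL$ is $\Sigma^{2q,q}\HZ\otimes\MU_{2q}$, and the $q$-th effective cover is $q$-connective in the homotopy $t$-structure. Also $\MGL_{2*,*}\cong\MU_{2*}$.

\begin{lemma}\label{lem:cells}
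The spectrum $I^m$ is a filtered colimit of finite extensions of spheres $S^{2q-m,q}$ with $q\ge m$.
\end{lemma}

\begin{proof}
The spectrum $\MGL$ is a filtered colimit of Thom spectra of rank zero virtual bundles on Grassmannians. Filter a Grassmannian by open subsets, starting with the open Schubert cell and adding one cell at a time. The open cell gives the unit. By homotopy purity, a cell of codimension $q\ge1$ contributes $S^{2q,q}$. This proves the case $m=1$, and tensor products give the rest.
\end{proof}

Following \cite{BKWX22}, let $\SH(F)_{c\ge0}$ be generated under colimits and extensions by Thom spectra of virtual bundles on smooth proper varieties. Put $\SH(F)_{c\ge d}=\Sigma^{d,0}\SH(F)_{c\ge0}$. These are the connective parts of a $t$-structure, and connectivities add under tensor products. Every compact object lies in some $\SH(F)_{c\ge d}$, and $I^m\in\SH(F)_{c\ge-m}$ by Lemma \ref{lem:cells}. We have
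\begin{equation}\label{eq:chow}
\MGL_{s,w}(Z)=0\qquad\text{if } Z\in\SH(F)_{c\ge d}\text{ and }s-2w<d.
\end{equation}
Indeed, duality and the Thom isomorphism reduce this to the vanishing of $\MGL^{a,b}(V)$ for $V$ smooth and $a>2b$.

There is a fiber sequence $\bS_{c\ge1}\to\bS\to\bS_{c=0}$, and $\bS_{c=0}$ is a commutative ring. If $Z$ is a Thom spectrum on a smooth proper variety, then the main theorem of \cite{BKWX22} gives
\begin{equation}\label{eq:ext}
\pi_{s,w}(\bS_{c=0}\otimes Z)\cong\Ext_{\MU_*\MU}^{2w-s,\,2w}(\MU_*,\MGL_{2*,*}Z).
\end{equation}
For example, if $Z=\End(\Sigma_+^\infty V)$, then the comodule on the right is the ring of cobordism correspondences of $V$.

\section{A vanishing line}\label{sec:van}
In this section $F$ is small and $p\ne\operatorname{char}F$. We prove the vanishing line, and then a nilpotent form of Galois descent.

\subsection{The Adams--Novikov tower modulo $(p,\rho,\tau)$}

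\begin{proposition}\label{prop:van}
For each compact $Y$ there is an integer $c$ such that, for all $m\ge0$,
\[\pi_{s,w}^F(Y\otimes A\otimes I^m)=0\qquad\text{if }s-2w+m>c.\]
\end{proposition}

\begin{proof}
We first take $Y=\bS$ and work over a finitely generated extension $k$ of $F$ with $\mathrm{vcd}_p(k)\le\delta$. In Steps 1--3, the letter $c$ denotes constants which depend only on $\delta$, $K$ and $\tau$.

\emph{Step 1: motivic cohomology.} The \'etale localization of $\HZ/p$ has homotopy groups $\pi^k_{s,w}=H^{-s}(k,\mu_p^{\otimes-w})$. By the norm residue theorem \cite{Voe11}, $\pi_{s,w}^k(\HZ/p)$ maps isomorphically to this group if $s\ge w$. It vanishes if $s<w$. Let $Q$ be the cofiber of the localization map. Then $\pi_{s,w}^kQ$ is $H^{-s}(k,\mu_p^{\otimes-w})$ if $s<w$, and is zero otherwise.

Multiplication by $\rho$ is a bijection $H^a(k,\mu_p^{\otimes b})\to H^{a+1}(k,\mu_p^{\otimes b+1})$ for $a>\delta$. For $p$ odd or $\sqrt{-1}\in k$ both groups vanish. Otherwise, use the long exact sequence of the extension $k(\sqrt{-1})/k$. Since $\rho$ preserves $s-w$, the groups $\pi^k_{s,w}$ of $\HZ/(p,\rho)$ and of $Q/\rho$ vanish for $s<-\delta-1$. Those of $Q/\rho$ also vanish for $s>w$. So if $\pi_{s,w}^k(Q/\rho)\ne0$, then
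\[s-2w\le-s\le\delta+1.\]

Now $K$ is a finite extension of shifts of $\bS/(p,\rho)$, and so is $A$. The \'etale localization of $\HZ\otimes A$ vanishes by Theorem \ref{thm:beo}(1). Hence $\HZ\otimes A$ is a finite extension of shifts of $Q/\rho$. We conclude that
\begin{equation}\label{eq:bounds}
\pi_{s,w}^k(E\otimes K)=0\ \text{ if }s<-c,\qquad \pi_{s,w}^k(E\otimes A)=0\ \text{ if }s-2w>c
\end{equation}
for $E=\HZ$.

\emph{Step 2: algebraic cobordism.} Both bounds are preserved by $\Sigma^{2q,q}$ for $q\ge0$. They therefore hold for the slices of $\MGL$. The effective covers of $\MGL$ become arbitrarily connective, so \eqref{eq:bounds} holds for $E=\MGL$. By Lemma \ref{lem:cells},
\begin{align}
\pi_{s,w}^k(\MGL\otimes K\otimes I^m)&=0\quad\text{if }s<-c,\label{eq:b1}\\
\pi_{s,w}^k(\MGL\otimes A\otimes I^m)&=0\quad\text{if }s-2w+m>c.\label{eq:b2}
\end{align}

\emph{Step 3: the sphere.} We use the cofiber sequences $I^{m+1}\to I^m\to\MGL\otimes I^m$. If $s<-c$, then \eqref{eq:b1} shows that every $x\in\pi_{s,w}^kK$ lifts to $K\otimes I^m$ for all $m$. Since $I^m$ is $m$-effective, $x$ has infinite slice filtration. Thus $x=0$ by Theorem \ref{thm:beo}(2).

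It follows that $\pi_{s,w}^kA=0$ for $s<-c$. Lemma \ref{lem:cells} then gives $\pi_{s,w}^k(A\otimes I^m)=0$ for $m>s+c$. Descending induction on $m$, using \eqref{eq:b2}, shows that this group vanishes whenever $s-2w+m>c$.

\emph{Step 4: compact objects.} The objects $Y$ satisfying the proposition form a thick subcategory. So we may take $Y=D\Sigma_+^\infty U$, with $U$ smooth of dimension $d$. The function fields of \'etale $U$-schemes have $\mathrm{vcd}_p\le\mathrm{vcd}_p(F)+d$. Homotopy sheaves are unramified \cite{Mor12}, so their sections inject into their generic stalks. By Step 3, the sheaf $\underline\pi_{s,w}(A\otimes I^m)$ therefore vanishes on the small Nisnevich site of $U$ when $s-2w+m>c$. We conclude by the descent spectral sequence
\[H^a_{\mathrm{Nis}}(U,\underline\pi_{s+a,w}(A\otimes I^m))\implies\pi_{s,w}^F(Y\otimes A\otimes I^m),\qquad 0\le a\le d.\qedhere\]
\end{proof}

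Let $\Psi$ be the fiber of $\bS\to\Set$.

\begin{corollary}\label{cor:van}
For each compact $(p,\rho)$-torsion $Y$ there is an integer $c$ such that $\pi_{s,w}^F(Y\otimes\Psi\otimes I^m)=0$ whenever $m\ge0$ and $s-2w+m>c$.
\end{corollary}

\begin{proof}
We may replace $Y$ by $Y\otimes K$. The spectrum $K\otimes\Psi$ is the fiber of $K\to K[\tau^{-1}]$. It is a filtered colimit of finite extensions of the spectra $\Sigma^{-1,ar}A$ with $a\ge1$. These shifts have negative Chow degree, so Proposition \ref{prop:van} applies.
\end{proof}

\subsection{Galois descent}
Let $F'/F$ be a finite Galois extension. Let $B\in\SH(F)$ be the pushforward of the unit of $\SH(F')$. It is a commutative ring with underlying spectrum $\Sigma_+^\infty\operatorname{Spec}F'$, and $\pi_{**}^F(Z\otimes B)=\pi_{**}^{F'}(Z)$. Let $J$ be the fiber of $\bS\to B$. The next argument is an instance of nilpotent descent in the sense of \cite{MNN17}.

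\begin{lemma}\label{lem:desc}
If $Y$ is compact and $(p,\rho)$-torsion, then $J^{\otimes m}\otimes Y\otimes\Set\to Y\otimes\Set$ is null for some $m$.
\end{lemma}

\begin{proof}
Let $\check C$ be the suspension spectrum of the \v Cech nerve of $\operatorname{Spec}F'\to\operatorname{Spec}F$. The map $\check C\otimes Y\otimes\Set\to Y\otimes\Set$ is an \'etale equivalence between \'etale local objects, so it is an equivalence. By compactness, $Y\to Y\otimes\Set$ lifts through a finite skeleton of $\check C$. Extend this lift $\Set$-linearly. We see that $Y\otimes\Set$ is a retract of its tensor product with that skeleton, so it lies in the thick ideal generated by $B$. Finally, the objects $Z$ such that some $J^{\otimes m}\otimes Z\to Z$ is null form a thick ideal containing $B$.
\end{proof}

\begin{lemma}\label{lem:etnil}
Let $R$ be a compact $(p,\rho)$-torsion ring.
\begin{enumerate}
\item For any ring $E$, a homogeneous element of $\pi_{**}^F(R\otimes\Set\otimes E)$ is nilpotent if it becomes nilpotent over $\overline F$.
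\item A homogeneous element of $\pi_{**}^F(R\otimes\Set)$ is nilpotent if its image in $\pi_{**}^F(R\otimes\Set\otimes\MGL)$ is nilpotent.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), some power of the element vanishes over a finite Galois extension $F'$, by continuity. That power lifts to $J\otimes R\otimes\Set\otimes E$, so it is nilpotent by Lemma \ref{lem:desc}. For (2), we may pass to $\overline F$ by (1). By \eqref{eq:rig}, the claim is then the classical nilpotence theorem \cite{DHS88} for the ring $\Rea_pR$.
\end{proof}

\part{Nilpotence and periodicity}\label{part2}

\section{The nilpotence theorem}\label{sec:nil}
In this section we prove Theorem \ref{A}.

\begin{thm}\label{thm:nil}
Let $X\in\SH(F)_\Lambda$ be compact. Let $f\colon\Sigma^{s,w}X\to X$ be a map with $r_\alpha f$ nilpotent for all $\alpha$. Then $f$ is nilpotent in each of the following cases.
\begin{enumerate}
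\item $s\ge2w$ and $\MGL\otimes f$ is nilpotent.
\item $s\le2w$ and $\bS_{c=0}\otimes f$ is nilpotent.
\item $s>2w$, and $\HQ\otimes f$ and all $\Rea_p(f)/p$ for $p\notin\Lambda^\times$ are nilpotent.
\end{enumerate}
\end{thm}

\begin{proof}
Put $R=\End(X)$ and $T=f^{-1}X$. We must show that $T=0$, and we may replace $f$ by an iterate. In case (1) we may thus assume that $f$ lifts to $I\otimes R$.

In case (2) we may assume that $f$ lifts to $\bS_{c\ge1}\otimes R$. The Chow $t$-structure is generated by compact objects. So $\bS_{c\ge1}$ is a filtered colimit of objects built from the generators of $\SH(F)_{c\ge1}$ by finite colimits and extensions. Hence $f$ lifts to $P\otimes R$ for one such object $P\to\bS$.

\emph{Step 1: reduction to a small field.} The real hypothesis says that $T[\rho^{-1}]=0$. Equivalently, a power of $\rho$ kills an iterate of $f$. By continuity, $X$, $f$ and this relation descend to a small subfield. So do the lift in case (1), the object $P$ with its finite construction and the lift in case (2), and the rational condition in case (3). The \'etale realizations are unchanged. We may therefore assume that $F$ is small.

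In case (2), the map $\MGL\otimes f$ is also nilpotent. Indeed, $f^N$ has Chow degree at most $0$ and lifts to $P^{\otimes N}\otimes R$. This object lies in $\SH(F)_{c\ge1}$ for large $N$, so \eqref{eq:chow} applies.

\emph{Step 2: $T\otimes A=0$ for every $p\notin\Lambda^\times$.} Write $\End(X\otimes A)=Y\otimes A$ with $Y=R\otimes DA$, and let $c$ be the constant of Proposition \ref{prop:van} for $Y$. Let $x_N\in\pi_{**}(Y\otimes A)$ be the class of $f^N\otimes A$. Its Chow degree is $d=N(s-2w)$. It suffices to find $N$ and $m\ge0$ such that $x_N$ lifts to $Y\otimes A\otimes I^m$ and $d+m>c$.

In case (1), take $m=N>c$. In case (3), take $m=0$ and $N$ large.

In case (2), choose $c'$ with $Y\otimes A\in\SH(F)_{c\ge-c'}$. The class $x_N$ lifts to a class $\tilde x_N$ in the homotopy of
\[Z=P^{\otimes N}\otimes Y\otimes A\in\SH(F)_{c\ge N-c'}.\]
Put $m=N-c'-d$, which is nonnegative for large $N$. For $0\le a<m$, the obstruction to lifting from $Z\otimes I^a$ to $Z\otimes I^{a+1}$ lies in $\MGL_{**}(Z\otimes I^a)$. It has Chow degree $d<N-c'-a$, so it vanishes by \eqref{eq:chow}. Thus $\tilde x_N$ lifts to $Z\otimes I^m$, and so $x_N$ lifts to $Y\otimes A\otimes I^m$. Finally $d+m=N-c'$ exceeds $c$ for large $N$.

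\emph{Step 3: $T/p=0$.} By Step 2, $\tau$ is an equivalence on $T\otimes K$. Hence $T\otimes K\simeq T\otimes K\otimes\Set$. Apply Lemma \ref{lem:etnil} to the element $f\otimes K$ of the ring $\End(X\otimes K)$. We use its second part in cases (1) and (2), and its first part with \eqref{eq:rig} in case (3). We obtain $T\otimes K=0$. So $\rho$ is an equivalence on $T/p^i$. Since $T[\rho^{-1}]=0$, we get $T/p^i=0$.

\emph{Step 4: $T=0$.} By Step 3, $T$ is rational. Since $T[\rho^{-1}]=0$, we have $T=T^+=\HQ\otimes T$. This vanishes by hypothesis in case (3). In the other cases it vanishes because $\HQ$ is an $\MGL$-module.
\end{proof}

\begin{corollary}\label{cor:msp}
Let $S$ be a noetherian scheme of finite dimension whose positive residue characteristics are invertible in $\Lambda$. Let $f\colon\Sigma^{s,w}X\to X$ be a self-map of a compact object of $\SH(S)_\Lambda$ with $s\ge2w$. Then $f$ is nilpotent if and only if $\MSp\otimes f$ is nilpotent.
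\end{corollary}

\begin{proof}
Pullbacks to residue fields are jointly conservative \cite[Proposition B.3]{BH21}. Applying this to $f^{-1}X$, we may assume that $S$ is the spectrum of a field. Suppose that $\MSp\otimes f^{-1}X=0$. There is a ring map $\MSp\to\MGL$, so $\MGL\otimes f$ is nilpotent. We have $r_\alpha\MSp\simeq\MU$ \cite[Section 4]{BH20}, so $r_\alpha f$ is nilpotent by \cite{DHS88}. Now apply Theorem \ref{thm:nil}(1).
\end{proof}

\section{Two limits of the theorem}\label{sec:sharp}
In this section we prove Theorem \ref{B}. Nothing later depends on it.

\subsection{Negative Chow degree}
The first example is built from a familiar non-nilpotent family; compare \cite{AM17,Hor15}.

\begin{proposition}\label{prop:sharp}
Suppose $\operatorname{char}F\ne2$ and $w\le s<2w$. Then a finite sum of shifts of $\bS/2$ has a non-nilpotent self-map of bidegree $(s,w)$ which is nilpotent in $\MGL$ and in all real realizations.
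\end{proposition}

\begin{proof}
By Theorem \ref{thm:per} below, $\bS/2$ has a self-map $v$ inducing $v_1^N$ for some $N>0$. Put $g=\eta^{N(2w-s)}v^{s-w}$, of bidegree $(Ns,Nw)$. It is zero in $\MGL$. Its real realizations are nilpotent, because $r_\alpha\eta=\pm2$.

Consider the Adams--Novikov spectral sequence with $E_1$-terms $\MGL_{a,b}(I^m/2)$. These vanish for $a-2b+m<0$ by \eqref{eq:chow}. The terms with $a-2b+m=0$ form the classical cobar complex of $\MU_*/2$. Since $d_r$ raises $a-2b+m$ by $r-1$, no nonzero class of $\Ext_{\MU_*\MU}(\MU_*,\MU_*/2)$ is hit by a differential. The restriction of $\eta^kv^l$ to the bottom cell is detected by $\alpha_1^kv_1^{Nl}$, which is nonzero \cite[Theorem 5.2.2]{Rav86}. So $g$ is not nilpotent.

Let $X=\bigoplus_{k=0}^{N-1}\Sigma^{ks,kw}\bS/2$. Define $\Sigma^{s,w}X\to X$ by the identity on the common summands and by $g$ on the remaining one. Its $N$-th iterate is $g$ on each summand.
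\end{proof}

\subsection{Smash powers}
The constant in Proposition \ref{prop:van} depends on the dimensions of the varieties from which $Y$ is built. These stay fixed when we iterate a self-map, but they grow when we take smash powers. The next example shows that this difference is essential. The idea of detecting unramified products by degenerating elliptic curves is due to Gabber \cite[Appendix]{CT02}.

\begin{proposition}\label{prop:smash}
Let $\lambda\in\C$ be transcendental, and let $C$ be the elliptic curve $y^2=x(x-1)(x-\lambda)$. There is a map $\varphi\colon\Sigma_+^\infty C\to\bS$ in $\SH(\C)$ such that $\varphi^{\otimes2}$ is zero after tensoring with $\MGL$ or $\bS_{c=0}$, but $\varphi^{\otimes N}\ne0$ for all $N$.
\end{proposition}

\begin{proof}
The divisor of $u=x-1$ is divisible by two, so $\sqrt u$ defines an \'etale double cover $C'\to C$. Let $t\in[\Sigma_+^\infty C,\bS]$ be its Euler characteristic, and put $\varphi=t-2$. Since $C'\times_CC'=C'\sqcup C'$, we have $t^2=2t$. Hence $\varphi^2=-2\varphi$.

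For a curve, the slice spectral sequence gives $\MGL^{0,0}(C)\cong K_0(C)=\Z\oplus\operatorname{Pic}(C)$. The image of $\varphi$ has rank zero. It therefore has square zero, and so it is $2$-torsion. Thus it lies in $\operatorname{Pic}^0(C)$, where it is also divisible by $2$. Its external square in $\MGL^{0,0}(C\times C)$ is therefore zero. By \eqref{eq:ext}, $[\Sigma_+^\infty(C\times C),\bS_{c=0}]$ is the subgroup of primitives in $\MGL^{0,0}(C\times C)$. This proves the first claim.

At the generic point of $C$, the class $t$ is the trace form $\langle1,u\rangle$ \cite{Hoy14}. So the image of $\varphi^{\otimes N}$ in the Witt ring of $\C(C^N)$ is the Pfister form
\[q=\bigotimes_{k=1}^N\langle1,x_k-1\rangle.\]
It remains to show that $q$ is anisotropic.

Choose a valuation on $\C$, trivial on $\Q$, for which $\lambda-1$ has positive value. Let $\kappa$ be its residue field. Take the Gauss valuation on $\C(x_1,\dots,x_N)$ and extend it to $\C(C^N)$, an extension of degree $2^N$. The residue $z_k$ of $y_k/(x_k-1)$ satisfies $z_k^2=x_k$. By degrees, the residue field is $\kappa(z_1,\dots,z_N)$. The form $q$ reduces to $\bigotimes_k\langle1,z_k^2-1\rangle$. This form is anisotropic, by Springer's theorem applied successively at $z_1=1,\dots,z_N=1$. Hence $q$ is anisotropic.
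\end{proof}

\section{Lifting self-maps}\label{sec:lift}
From now on we work in $\SH(F)_{(p)}$ with $p\ne\operatorname{char}F$, and we fix $n\ge1$. In this section we construct $v_n$-self maps on $(p,\rho)$-torsion objects.

\begin{definition}
A \emph{$v_n$-self map of exponent $N>0$} on a compact $X$ is a self-map of bidegree $(2N(p^n-1),N(p^n-1))$ whose image in $\MGL_{**}\End(X)$ is $v_n^N$.
\end{definition}

We always take $N$ even. Write $\pi_\bullet Z=\bigoplus_k\pi_{4k,2k}Z$. The symmetry of the tensor product introduces no signs in these degrees. All elements below are homogeneous.

\subsection{A lifting lemma}
We use two standard facts.
\begin{itemize}
\item[(F1)] If $p$ is nilpotent in a ring, and $x,y$ are commuting elements with $x-y$ nilpotent, then $x^q=y^q$ for every large power $q$ of $p$. This follows from the binomial theorem.
\item[(F2)] If $P=R_1\times_{R_0}R_2$ is a pullback of rings, then the kernel of $\pi_\bullet P\to\pi_\bullet R_1\times\pi_\bullet R_2$ has square zero. Indeed, its elements lift to the fiber of $P\to R_1$, on which $P$ acts through $R_2$.
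\end{itemize}
Let $T$ and $E$ be commutative rings. Define commutative rings by
\[T_0=T,\qquad T_{m+1}=T_m\times_{T_m\otimes E}E.\]
Taking total fibers gives
\begin{equation}\label{eq:fib}
\operatorname{fib}(\bS\to T_m)\simeq\operatorname{fib}(\bS\to T)\otimes\operatorname{fib}(\bS\to E)^{\otimes m}.
\end{equation}

\begin{lemma}\label{lem:lift}
Let $R$ be a ring in which $p$ is nilpotent. Let $v\in\pi_\bullet(R\otimes E)$ and $y\in\pi_\bullet(R\otimes T)$ have the same degree. Suppose that:
\begin{itemize}
\item[(a)] left and right multiplication by $v$ on $R\otimes E$ are homotopic;
\item[(b)] the two images of $v$ in $\pi_\bullet(R\otimes E\otimes E)$ differ by a nilpotent element;
\item[(c)] the images of $y$ and $v$ in $\pi_\bullet(R\otimes T\otimes E)$ differ by a nilpotent element.
\end{itemize}
Then for each $m\ge1$, some positive power of $v$ lifts along $R\otimes T_m\to R\otimes E$.
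\end{lemma}

\begin{proof}
By (a), $v$ is central in $\pi_\bullet(R\otimes T'\otimes E)$ for every commutative ring $T'$. In particular, the two elements in (b) commute. So (a) and (b) pass to powers of $v$.

We construct $y_m\in\pi_\bullet(R\otimes T_m)$ such that $y_m-v$ is nilpotent in $\pi_\bullet(R\otimes T_m\otimes E)$, replacing $v$ by a power at each stage. Start with $y_0=y$. Given $y_m$, we may use (F1) to pass to powers so that $y_m=v$ in this ring. Then the pair $(y_m,v)$ lifts to an element $y_{m+1}\in\pi_\bullet(R\otimes T_{m+1})$.

The ring $R\otimes T_{m+1}\otimes E$ is a pullback of $R\otimes T_m\otimes E$ and $R\otimes E\otimes E$. The element $y_{m+1}-v$ maps to zero in the first. It maps to a nilpotent element in the second, by (b). So it is nilpotent by (F2).
\end{proof}

\subsection{The torsion case}

\begin{proposition}\label{prop:tors}
Every compact $(p,\rho)$-torsion $X$ of type $\ge n$ has a $v_n$-self map.
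\end{proposition}

\begin{proof}
By continuity we may assume that $F$ is small. Put $R=\End(X)$.

\emph{Step 1: the geometric point.} The finite spectrum $\Rea_pX$ has type $\ge n$. By \cite[Theorem 9]{HS98}, there is $y\in\pi_*\Rea_pR$ which induces $v_n^N$ in the classical Morava $K$-theory $K(n)$, and zero in $K(m)$ for $m\ne n$. After iterating, we may assume that $N$ is even and include $m=\infty$.

Consider $y-v_n^N\in\MU_*\Rea_pR$. Its image in $K(m)_*(\MU\otimes\Rea_pR)$ is zero for every $m$. For $m<n$ that ring is zero. For $m\ge n$, the image of $v_n\in\MU_*$ in $K(m)_*\MU$ is $v_n\in K(n)_*$ if $m=n$, and is zero if $m>n$. By \cite[Theorem 3]{HS98}, $y-v_n^N$ is nilpotent. By (F1), we may assume that it is zero.

By \eqref{eq:rig} and continuity, there are now a finite Galois extension $F'/F$ and an element $y\in\pi_\bullet^{F'}(R\otimes\Set)$ whose image in $\pi_\bullet^{F'}(R\otimes\Set\otimes\MGL)$ is $v_n^N$.

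\emph{Step 2: descent to $F$.} We apply Lemma \ref{lem:lift} to the ring $R\otimes\Set$, with $T=0$, with $E=B$, and with our element $y$ in the role of $v$. Condition (c) is empty.

The commuting elements $y\otimes1$ and $1\otimes y$ of $\pi_\bullet^{F'}(R\otimes R^{\mathrm{op}}\otimes\Set)$ agree after tensoring with $\MGL$. By Lemma \ref{lem:etnil}(2) and (F1), they are equal after we replace $y$ by a power. They act on $R\otimes\Set\otimes B$ by left and right multiplication, so (a) holds.

We have $B\otimes B\simeq\prod_{g}B$, with $g$ running over $\mathrm{Gal}(F'/F)$. So (b) asks that each $y-gy$ be nilpotent. This follows from Lemma \ref{lem:etnil}(2), since $v_n^N$ is Galois invariant.

Choose $m$ as in Lemma \ref{lem:desc} for $Y=R$. A power $y^q$ lifts to $R\otimes\Set\otimes T_{m+1}$. By \eqref{eq:fib}, its boundary in $\pi_{**}(R\otimes\Set\otimes J)$ comes from $R\otimes\Set\otimes J^{\otimes m+1}$, and so it vanishes. Thus $y^q$ is defined over $F$.

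After renaming, we have $y\in\pi_\bullet^F(R\otimes\Set)$ such that $y-v_n^N\in\pi_\bullet^F(R\otimes\Set\otimes\MGL)$ vanishes over $F'$. This difference is nilpotent by Lemma \ref{lem:etnil}(1).

\emph{Step 3: lifting to $R$.} We apply Lemma \ref{lem:lift} to $R$, with $T=\Set$, $E=\MGL$ and $v=v_n^N$. Condition (a) is clear, and (c) is Step 2. For (b), recall that $\eta_L(v_n)\equiv\eta_R(v_n)$ modulo $(v_0,\dots,v_{n-1})$ in $(\MU_*\MU)_{(p)}$. The elements $v_0,\dots,v_{n-1}$ are central in $\pi_{2*,*}(R\otimes\MGL\otimes\MGL)$, and they are nilpotent there because $X$ has type $\ge n$.

So for every $m\ge1$, some power of $v_n$ lifts to $\pi_\bullet(R\otimes T_m)$. By \eqref{eq:fib}, the obstruction to lifting it further to $\pi_\bullet R$ lies in $\pi_{**}(R\otimes\Psi\otimes I^m)$, in Chow degree $-1$. By Corollary \ref{cor:van}, all these groups vanish for $m>c+1$. This bound does not depend on the power of $v_n$, so the lift exists.
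\end{proof}

\section{The periodicity theorem}\label{sec:per}
In this section we remove the hypothesis on $\rho$ and prove Theorem \ref{C}. Write $\cC_n=\cC_n(F)$. By Theorem \ref{thm:nil}(1), $p$ acts nilpotently on every object of $\cC_1$.

\subsection{Balanced self-maps}
Real realization halves the degree of a $v_n$-self map. This suggests the following normalization.

\begin{definition}
A $v_n$-self map $f$ of exponent $N$ on $X$ is \emph{balanced} if, for every ordering $\alpha$, the image of $r_\alpha f$ in $\MU_*\End(r_\alpha X)$ is $v_n^{N/2}$.
\end{definition}

With Theorem \ref{thm:nil} in hand, the next lemma follows the argument of \cite[Section 3]{HS98}.

\begin{lemma}\label{lem:thick}
Let $f$ and $g$ be balanced $v_n$-self maps of $X,Y\in\cC_n$. Then there are $a,b>0$ such that $g^bh=hf^a$ for all $h\colon X\to Y$. The objects of $\cC_n$ which have a balanced $v_n$-self map form a thick ideal.
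\end{lemma}

\begin{proof}
After iterating, $f$ and $g$ have the same exponent $N$. The self-maps $Df\otimes1$ and $1\otimes g$ of $DX\otimes Y$ commute. Their difference has Chow degree zero and vanishes in $\MGL$. Its real realizations vanish in $\MU$, so they are nilpotent \cite{DHS88}. By Theorem \ref{thm:nil}(1), the difference is nilpotent. The first claim follows from (F1).

The class in the second claim is closed under tensoring with compact objects. It is closed under retracts, because an iterate of $f$ commutes with any given idempotent.

Let $Z$ be the cofiber of $h\colon X\to Y$. We may assume that $gh=hf$, and choose a compatible self-map $\phi$ of $Z$. Consider the $\MGL$-linear self-map $\epsilon=\phi-v_n^N$ of $\MGL\otimes Z$. It vanishes on $\MGL\otimes Y$ and after projection to $\MGL\otimes\Sigma X$. So $\epsilon^2=0$. If $q$ is a power of $p$ which kills $Z$, then $\phi^q$ induces
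\[(v_n^N+\epsilon)^q=v_n^{Nq}+qv_n^{N(q-1)}\epsilon=v_n^{Nq}.\]
The same argument, with the same $q$, applies to each $\MU\otimes r_\alpha Z$. Thus $\phi^q$ is a balanced $v_n$-self map.
\end{proof}

We now need one example with nontrivial real realization.

\begin{lemma}\label{lem:norm}
There is a compact $W\in\SH(\Q)_{(p)}$ which has a balanced $v_n$-self map and whose real realization has type exactly $n$.
\end{lemma}

\begin{proof}
The field $\Q(i)$ has no orderings, so $\rho$ is nilpotent over it. Start with $\bS/p$, and repeatedly take cofibers of the maps given by Proposition \ref{prop:tors}. We obtain a finite cell complex $M$ over $\Q(i)$ with
\[\MGL\otimes M\simeq\MGL/(p,v_1^{i_1},\dots,v_{n-1}^{i_{n-1}}),\]
together with a $v_n$-self map $g\colon\Sigma^{2k,k}M\to M$ of some exponent $N$. The complex realization $M(\C)$ has type exactly $n$.

Let $\nu\colon\SH(\Q(i))\to\SH(\Q)$ be the norm functor of Bachmann--Hoyois \cite{BH21}. We use the following properties.
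\begin{itemize}
\item The functor $\nu$ is symmetric monoidal, and $\nu S^{2k,k}\simeq S^{4k,2k}$.
\item The real realization of $\nu Z$ is naturally $Z(\C)$. Indeed, $C_2$-equivariant Betti realization takes $\nu$ to the norm $N_e^{C_2}$ \cite[Section 11]{BH21}, and $\Phi^{C_2}N_e^{C_2}\simeq\mathrm{id}$ \cite{HHR16}.
\item The spectrum $\MGL$ is normed \cite[Section 16]{BH21}. So there is a unital map $\mu\colon\nu\MGL\to\MGL$ whose base change to $\Q(i)$ is the multiplication.
\end{itemize}
Let $W$ be the $p$-localization of the dualizable object $\nu M$. Let $u$ be the unit of $\MGL$ and put $x=v_n^N$. Then $u\otimes g=x\otimes\mathrm{id}_M$ as maps $\Sigma^{2k,k}M\to\MGL\otimes M$. Applying $\nu$ and composing with $\mu$ gives
\[u\otimes\nu g=(\mu\circ\nu x)\otimes\mathrm{id}_{\nu M}.\]
The element $\mu\circ\nu x$ becomes $x^2$ over $\Q(i)$. Since $\MGL_{2*,*}=\MU_{2*}$ over both fields, it equals $x^2$. So $\nu g$ is a $v_n$-self map of exponent $2N$. Its real realization is $g(\C)$, which induces $v_n^N$, up to a sign from the identification of spheres. Hence the square of $\nu g$ is balanced.
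\end{proof}

\begin{thm}\label{thm:per}
Every $X\in\cC_n$ has a balanced $v_n$-self map. Up to iteration, these maps are unique and commute with all morphisms of $\cC_n$.
\end{thm}

\begin{proof}
By Lemma \ref{lem:thick}, only existence remains. If $F$ has no orderings, then $\rho$ is nilpotent and Proposition \ref{prop:tors} applies. Otherwise $F$ contains $\Q$, and we pull $W$ back to $F$.

We claim that $X$ lies in the thick ideal generated by $\bS/\rho$ and $W$. Let $L$ be the finite localization which kills this ideal. Then $\rho$ is invertible on $L\bS$, and $r_\alpha L\bS\otimes r_\alpha W=0$ for all $\alpha$. By the classical thick subcategory theorem \cite[Theorem 7]{HS98}, $r_\alpha X$ lies in the thick subcategory generated by $r_\alpha W$. So every real realization of $LX=L\bS\otimes X$ vanishes, and $LX=0$. Since $X$ is compact, the claim follows \cite{Nee92}.

Now $X$ is a retract of $X\otimes DX\otimes X$. Hence it lies in the thick ideal generated by $X/\rho$ and $X\otimes W$, both of which belong to $\cC_n$. The first has a $v_n$-self map by Proposition \ref{prop:tors}, and this map is balanced because $r_\alpha(X/\rho)=0$. The second has a balanced $v_n$-self map by Lemma \ref{lem:norm}. We conclude by Lemma \ref{lem:thick}.
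\end{proof}

\subsection{The real obstruction}
The following theorem explains the examples of \cite{BGL22} which have no $v_1$-self map.

\begin{thm}\label{thm:iff}
Let $X$ be compact of type $\ge n$. If $p$ is odd, then $X$ has a $v_n$-self map. If $p=2$, then $X$ has one if and only if it has real type $\ge n$.
\end{thm}

\begin{proof}
If $p$ is odd, then $X^+\in\cC_n$ and $\MGL\otimes X^-=0$. Use Theorem \ref{thm:per} on $X^+$ and the zero map on $X^-$. If $p=2$, then sufficiency is Theorem \ref{thm:per}.

Suppose that $p=2$, that $X$ has a $v_n$-self map of bidegree $(2k,k)$, and that $K(n-1)_*r_\alpha X\ne0$ for some $\alpha$. By continuity we may assume that $F$ is finitely generated over $\Q$. A compact sheaf on a profinite space is locally constant, so the condition on $\alpha$ is open. The orderings induced by embeddings $F\to\R$ are dense. Indeed, by the Artin--Lang theorem, a nonempty basic open set of orderings defines a nonempty open set of real points on a smooth model of $F$. Such a set contains a point lying on no proper subvariety defined over $\Q$. We may therefore assume that $F=\R$.

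Equivariant Betti realization \cite{HO16} gives a finite $2$-local $C_2$-spectrum $Y$ with a self-map $\phi\colon\Sigma^{k(1+\sigma)}Y\to Y$. The underlying map of $\phi$ is a $K(n)$-equivalence, and $K(n-1)_*\Phi^{C_2}Y\ne0$. We use the theorem of Balmer--Sanders \cite{BS17} that, for a finite $2$-local $C_2$-spectrum $Z$,
\begin{equation}\label{eq:bs}
K(n)_*\Phi^eZ=0\implies K(n-1)_*\Phi^{C_2}Z=0.
\end{equation}
Applied to the cofiber of $\phi$, it shows that $\Phi^{C_2}\phi$ is a $K(n-1)$-equivalence. For $n=1$ this is impossible, since $k>0$ and the rational homology of $\Phi^{C_2}Y$ is nonzero and finite dimensional.

For $n\ge2$, choose a finite spectrum $V$ of type $n-1$ and a $v_{n-1}$-self map $v\colon\Sigma^lV\to V$ with $K(n)_*v=0$. An automorphism of a finitely generated graded $K(n-1)_*$-module has an iterate which is a power of $v_{n-1}$. So after iterating, we may assume that $k=l$, and that $v$ and $\Phi^{C_2}\phi$ induce the same power of $v_{n-1}$ in $K(n-1)$-homology. Consider
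\[\psi=\phi\otimes1-1\otimes N_e^{C_2}v\colon\ \Sigma^{k(1+\sigma)}Y\otimes N_e^{C_2}V\to Y\otimes N_e^{C_2}V.\]
The underlying map of $N_e^{C_2}v$ is $v\otimes v$, so $\Phi^e\psi$ is a $K(n)$-equivalence. On the other hand, $\Phi^{C_2}\psi$ induces zero on $K(n-1)_*(\Phi^{C_2}Y\otimes V)$, which is nonzero. The cofiber of $\psi$ contradicts \eqref{eq:bs}.
\end{proof}

\subsection{Application to the chromatic filtration}
Over the prime field, put $M_1=\bS/p$. Given $M_n\in\cC_n$, let $M_{n+1}$ be the cofiber of a balanced $v_n$-self map $f_n$ of $M_n$, of exponent $i_n$. Then $M_{n+1}\in\cC_{n+1}$, and
\[\MGL\otimes M_{n+1}\simeq\MGL/(p,v_1^{i_1},\dots,v_n^{i_n}).\]

\begin{thm}\label{thm:moore}
For every field $F$ of characteristic different from $p$, the thick ideal $\cC_n(F)$ is generated by $M_n$. Moreover $\bigcap_n\cC_n(F)=0$.
\end{thm}

\begin{proof}
The first claim holds for $n=1$, since $p$ is nilpotent on objects of $\cC_1$. Assume it for $n$, and let $X\in\cC_{n+1}$. The map $X\otimes f_n$ is nilpotent in $\MGL$, and its real realizations are nilpotent in $\MU$. By \cite{DHS88} and Theorem \ref{thm:nil}(1), it is nilpotent. So $X\otimes M_n$ is a retract of $X\otimes M_n/f_n^a$ for some $a$, and it lies in the thick ideal generated by $M_{n+1}$. By induction $X$ lies in the thick ideal generated by $M_n$, hence in the one generated by $X\otimes M_n$. This proves the first claim.

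Let $X\in\bigcap_n\cC_n$ and put $R=\End(X)$. Motivic cohomology vanishes in negative weights, so $\pi_{s,w}(\HZ/p\otimes R)=0$ for all $w$ greater than some $w_0$. Choose $n$ with $d=p^n-1>w_0$. Extend $v_n$ to a set of polynomial generators of $(\MU_*)_{(p)}$. Let $k(n)$ be the quotient of $\MGL$ by $p$ and the other generators, so that $k(n)/v_n\simeq\HZ/p$.

By the choice of $n$, multiplication by $v_n$ is injective on $\pi_{2ad,ad}(k(n)\otimes R)$ for all $a\ge0$. A power of $v_n$ kills $1\in\MGL_{0,0}R$. So the image of $1$ in $k(n)_{0,0}R$ is zero, and therefore $\HZ/p\otimes R=0$. The slice tower of $\MGL$ now gives $\pi_{**}(\MGL/p\otimes R)=0$. Since $p$ is nilpotent on $R$, we get $\MGL\otimes R=0$.

Each $r_\alpha X$ is a finite spectrum of infinite type, so it vanishes. Theorem \ref{thm:nil}(1), applied to the identity, shows that $X=0$.
\end{proof}

\begin{corollary}
Every nonzero compact $p$-power torsion $X\in\SH(F)$ has a non-nilpotent $v_n$-self map for some $n\ge1$.
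\end{corollary}

\begin{proof}
Choose $n$ with $X\in\cC_n$ and $X\notin\cC_{n+1}$, and take a balanced $v_n$-self map. If it were nilpotent, then $X$ would lie in $\cC_{n+1}$.
\end{proof}

\begin{remark}
By Theorem \ref{thm:moore}, the finite localization $L_n^f$ which kills $\cC_{n+1}(F)$ commutes with field extensions. By Theorem \ref{thm:per}, the telescope of a balanced $v_n$-self map of $X\in\cC_n$ does not depend on the choice of map. The $v_n$-periodic layers of $\pi_{**}^F(\bS)$ which motivate \cite{CQ21,Mor25} are therefore defined at all heights and over every field of characteristic different from $p$.
\end{remark}

\end{document}
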